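# Learning $k$-Term DNF Faster Than $n^k$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the time needed to learn a $k$-term DNF formula over $n$ variables from random examples under an arbitrary distribution. The textbook algorithm rewrites the formula as a $k$-CNF and examines all $n^k$ clauses. To our knowledge, the leading constant in this exponent has not been improved since the 1980s. We give an algorithm that runs in time $n^{(1-\alpha)k}+\mathrm{poly}(n,1/\epsilon)$ for an absolute constant $\alpha>0$. We obtain the same exponent for arbitrary Boolean functions of $k$ terms. The starting point is an idea from Pensia's subquadratic algorithm for robust sparse mean estimation: plentiful witnesses can be found by sampling, and scarce ones by fast correlation detection.

## 1 Introduction

Learning DNF formulas from random examples is one of the founding problems of computational learning theory [Val84]. We work in the original model, which makes no assumption on the input distribution and allows no queries.

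**Definition 1.1 (PAC Learning).** A learner for a class $\mathcal C$ receives $\epsilon\in(0,1/2)$ and independent examples $(x,f(x))$. Here $f\in\mathcal C$ is unknown and $x$ follows an unknown distribution on $\{0,1\}^n$. With probability at least $2/3$, the learner must output a hypothesis $h$ with $\Pr[h(x)\ne f(x)]\le\epsilon$. Its running time also bounds the time to evaluate $h$.

A *term* is a conjunction of any number of literals. We focus on formulas with few terms.

**Problem 1.2 (Learning $k$-Term DNF).** PAC learn the class of disjunctions of $k$ terms.

Pitt and Valiant [PV88] proved that this problem is NP-hard for $k\ge2$ if the hypothesis must itself be a $k$-term DNF. They also observed that the hardness disappears with a larger hypothesis class. By distributivity, a $k$-term DNF is a conjunction of clauses of width $k$. One can therefore list all such clauses and delete those that are falsified by a positive example [Val84].

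For fixed $k$, this list has $\Theta(n^k)$ entries. The faster algorithms that we know of need queries, a special distribution, or a value of $k$ that is polynomial in $n$ (see Section 1.3). This raises the following question.

**Question 1.3.** *Can $k$-term DNF be learned in time $n^{o(k)}$?*

Even a much smaller improvement faces several obstacles. The formula may have $\Omega(n^k)$ clauses when written as a CNF. Each clause may be falsified with probability only about $n^{-k}$. At the other extreme, a few useful clauses may be hidden among $n^k$ useless ones.

**Question 1.4.** *Can $k$-term DNF be learned in time $n^{(1-\Omega(1))k}$?*

We answer Question 1.4 affirmatively.

### 1.1 Our Results

**Theorem 1.5 (Learning $k$-Term DNF).** There is an absolute constant $\alpha>0$ such that $k$-term DNF formulas are PAC learnable in time
$$n^{(1-\alpha)k}+\mathrm{poly}(n,1/\epsilon).$$
The polynomial does not depend on $k$.

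The same bound applies to the number of examples. By negating the labels, the theorem also covers CNF formulas with $k$ clauses. By treating each clause of width $w$ as a variable, it gives the same saving in the exponent for disjunctions of $k$ CNFs of width $w$. Our value of $\alpha$ is very small, and we have not optimized it.

Blum and Singh [BS90] extended the $n^{k+O(1)}$ bound from disjunctions to arbitrary Boolean functions of $k$ terms. Our improvement extends as well, with a worse dependence on $\epsilon$.

**Theorem 1.6 (Learning Functions of $k$ Terms).** There is an absolute constant $\alpha>0$ such that the class of functions $F(T_1,\dots,T_k)$, where $F$ is an unknown Boolean function and the $T_i$ are unknown terms, is PAC learnable in time
$$n^{(1-\alpha)k}+\mathrm{poly}(n)+(k/\epsilon)^{O(k)}.$$

### 1.2 Overview of Techniques

Consider a DNF. Call a tuple of literals *genuine* if its literals come from distinct terms, and say that it *hits* an example if all of its literals are false there. A genuine $k$-tuple hits only negative examples, and every negative example is hit by one.

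**Correlation Detection and Its Margin Requirement.** Splitting a tuple into two halves turns the search for a useful tuple into a search for a correlated pair of vectors. G. Valiant [Val15] showed how to find such a pair in subquadratic time, provided that few other pairs are even weakly correlated. An arbitrary distribution gives no such promise.

Pensia [Pen24] met the same obstacle in robust sparse mean estimation. He observed that when weakly correlated pairs are plentiful, sampling finds them, and they already suffice for progress. We use both parts of this observation.

**Scarce Tuples.** If a few genuine tuples account for the negative examples, one of them hits a noticeable fraction of the data. Correlation detection may return a different, much weaker tuple. We accept it, reweight the data, and repeat. When no correlation remains, the accumulated weights classify most of the region of the genuine tuple.

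**Plentiful Tuples.** If many genuine tuples are needed, we guess most of the literals of one at random. The remaining literals are few enough for exhaustive search.

**Very Light Tuples.** If every genuine tuple has probability close to $n^{-k}$, we cannot afford to see each of them even once. In this case, however, each example is hit by few of the relevant short tuples. The target then behaves like a rank-one matrix observed through sparse measurements, and we learn it with a cut-norm approximation algorithm.

**From One Rule to a Full Hypothesis.** These ideas find one reliable rule faster than exhaustive search. That rule may cover very few examples, so repeating the search would lose the saving. We therefore apply the fast search only to the last few terms, and enumerate literals for the others. A failed search is cheap. A successful one removes examples from the sample, so it cannot happen too often. The examples that survive are in the very light case.

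### 1.3 Related Work

**Learning DNF.** Klivans and Servedio [KS04] learn $k$-term DNF in time $2^{O(n^{1/3}\log n\log k)}$, which improves on $n^k$ only when $k$ is at least about $n^{1/3}$. Recent subexponential algorithms for agnostically learning disjunctions [DKR25] and for functions of halfspaces [APS26] also take superpolynomial time for constant $k$. With membership queries, the problem is fixed-parameter tractable [BR95, ANPS25]. Without queries, DNF formulas with $\omega(1)$ terms are not learnable in polynomial time, assuming local pseudorandom generators with polynomial stretch [DV21].

**Fast Correlation Detection.** Our detection step uses the method of [Val15], which amplifies correlations by powering and then aggregates them in blocks. The method was refined in [KKK18, Alm19]. It improved the exponent of [MOS04] for learning juntas under the uniform distribution. Juntas correspond to terms with one literal each, so the difficulty caused by long terms does not arise there. Correlation detection is applied to sparse estimation in [Pen24, IP26].

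**Sparse Examples and Boosting.** Matrix methods were used to learn from sparse examples in [HKS12, DLS13]. Our algorithm for the very light case follows that idea, together with the sampling approach to the cut norm [FK99]. We also use boosting [FS97], decision lists [Riv87], and Occam's razor [BEHW87].

## 2 Preliminaries

**Notation.** We index the $d=2n$ literals by $[d]$ and view terms as subsets of $[d]$. Labels are $\pm1$, with $+1$ meaning true. Lists of examples may contain repetitions. We count arithmetic operations on rational numbers, and $\tilde O(\cdot)$ hides factors $\mathrm{poly}(d,k)$.

A tuple $u\in[d]^j$ *hits* $x$ if every literal of $u$ is false at $x$. Its *region* $R_u$ is the set of points that it hits. The empty tuple hits every point. A region is *$\zeta$-pure* for a distribution if, conditioned on the region, some label has probability at least $1-\zeta$.

Let $f=F(T_1,\dots,T_k)$. A tuple is *genuine* for $f$ if its literals can be assigned to distinct terms that contain them. Prefixes of genuine tuples are genuine. For $I\subseteq[k]$, define
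$$Q_I(x)=\prod_{i\in I}\#\{\text{literals of }T_i\text{ that are false at }x\}.$$
Thus $Q_I$ is a sum of at most $d^{|I|}$ indicators of regions.

Suppose that $u$ is genuine, and fix an assignment. On $R_u$ the assigned terms are false, so $f$ agrees there with a function $f_u$ of the other $k-|u|$ terms. If $f$ is a DNF, so is $f_u$. If $v$ is genuine for $f_u$, then the concatenation $uv$ is genuine for $f$.

### 2.1 Deterministic Condition on the Target

Let $\mathcal C_\ell$ denote either the $\ell$-term DNFs or all functions of $\ell$ terms. We use only the following properties of these classes.

**Condition 2.1 (Layering).** Let $\eta\le1/1600$. Let $1=\lambda_0\le\lambda_1\le\dots\le\lambda_k\le\lambda$ be integers with $\lambda\ge1/\eta$. For every $\ell\le k$ and $f\in\mathcal C_\ell$, the following hold.

- **(L1)** Let $1\le s\le\ell$ and $\theta>0$, and put $\theta_i=\theta d^{s-i}\lambda_{s-i}$. Suppose that, in a list labeled by $f$, every genuine tuple of length $i\in[1,s]$ hits fewer than $\theta_i$ examples. Then all but at most $\eta\theta_0$ examples in the list share a label.
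- **(L2)** For every distribution and $1\le s\le\ell$, there is a family $\mathcal F$ of tuples of a common length $j\le s$ with $\sum_{u\in\mathcal F}\Pr[R_u]\ge1/(2\lambda)$. Either $j=s$ and all these tuples are genuine, or all their regions are $2\eta$-pure.
- **(L3)** For every distribution, there is $I\subseteq[\ell]$ with $|\mathbb E[fQ_I]|\ge1/\lambda$.

We verify the condition for the two classes in Sections 3.5 and 4.

### 2.2 Matrix Algorithms and Parameters

For a matrix $\mathbf A$, let $\|\mathbf A\|_{\infty\to1}$ be the maximum of $p^\top\mathbf Aq$ over vectors with entries in $[-1,1]$.

**Theorem 2.2 ([Cop82]).** An $r\times r^{0.17}$ matrix and an $r^{0.17}\times r$ matrix can be multiplied in $r^2\,\mathrm{polylog}(r)$ arithmetic operations.

**Theorem 2.3 ([AN06]).** There is a rational constant $\kappa\in(0,1)$ and a polynomial-time algorithm that, given a rational matrix $\mathbf A$, finds sign vectors $p,q$ with $p^\top\mathbf Aq\ge\kappa\|\mathbf A\|_{\infty\to1}$.

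Fix an integer $g\ge10$ such that, for large $V$, this algorithm takes time at most $V^{1/4}$ when the dimensions and the bit lengths of the entries are at most $V^{3/g}$. Put
$$\beta=\frac1{100g^2},\qquad K=\frac{\beta k}{4},\qquad b=\frac K{20000},\qquad a=K-b,\qquad J=k-K,$$
$$N=d^k,\qquad P=d^b,\qquad \sigma=\frac{\beta^2}{80000},\qquad \Lambda=\lceil100k\log_2d\rceil .$$
Note that $P^\beta=N^\sigma$.

We assume that $k$ is a multiple of a large absolute constant $k_0$. We choose $k_0$ so that $b$ and $k$ are multiples of $g$, and so that all constants and all factors hidden by $\tilde O$ are at most $P^{\beta/100}$.

### 2.3 Rules and Compression

A *rule* is a map $h$ from inputs to $\{-1,0,1\}$, where $0$ means that it abstains. Rules have prefix-free descriptions, and $|h|$ denotes the description length. Every rule that we construct can be evaluated in time $\tilde O(|h|)$. A rule that is constant on a region and abstains elsewhere has $|h|\le\Lambda$. Restricting a rule to a region adds at most $\Lambda$ bits.

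For a list $S$, let $\mathrm{cov}_S(h)$ be the number of examples on which $h$ does not abstain, and let $\mathrm{err}_S(h)$ be the number on which it predicts the wrong label. For a distribution $\mathcal D$, the corresponding probabilities are $\mathrm{cov}_{\mathcal D}(h)$ and $\mathrm{err}_{\mathcal D}(h)$.

**Definition 2.4 (Explaining a List).** A rule $h$ *explains $S$ at rate $\zeta$* if
$$\mathrm{err}_S(h)+|h|+\Lambda\le\zeta\,\mathrm{cov}_S(h).$$

The following form of Occam's razor is proved in Appendix A.

**Lemma 2.5.** Let $S'$ consist of $m$ independent examples from $\mathcal D$. With probability at least $1-2e^{-\Lambda}$, the following hold for all rules $h$.

1. $m\,\mathrm{err}_{\mathcal D}(h)\le2\,\mathrm{err}_{S'}(h)+8(|h|+\Lambda)$.
2. Suppose that $\mathcal D$ is uniform on a list $S$ with $|S|\ge m$. If $h$ explains $S'$ at rate $\zeta\le1/16$, then it explains $S$ at rate $36\zeta$.

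## 3 Learning Faster Than Exhaustive Search

**Theorem 3.1 (Learning under Layering).** Suppose that Condition 2.1 holds with $\lambda\le N^\sigma$. There is an algorithm that, given random examples of any $f\in\mathcal C_k$, satisfies the following with probability at least $2/3$.

- (Error) It outputs a hypothesis with error $O(k\eta)$.
- (Runtime) It runs in time $N^{1-\sigma/2}$.

Throughout this section, we have $1/\eta\le\lambda\le P^\beta$.

**Organization.** Section 3.1 outlines the algorithm. Section 3.2 treats the heavy and light cases. Section 3.3 combines them with sampling to find one rule. We prove Theorem 3.1 in Section 3.4 and Theorem 1.5 in Section 3.5.

### 3.1 Algorithmic Blueprint

The algorithm builds a decision list that compresses its sample. It uses three list sizes:
$$m_0=\lceil P^{1-4\beta}\rceil,\qquad m_*=\lceil d^KP^{-2\beta}\rceil,\qquad M=\lceil N^{1-2\beta}\rceil .$$

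1. Draw $M$ examples.
2. For each $J$-tuple, repeatedly take $m_*$ remaining examples from its region and look for a rule that explains them. Remove the examples that the rule covers. Move on when no rule is found or too few examples remain.
3. Classify the remaining examples with the algorithm for the light case.

In the region of a genuine $J$-tuple, the target depends on only $K$ terms. We will find a rule there in time $\tilde O(m_*)$, which is polynomially less than $d^K$. There are $d^J$ tuples and at most $M\ll d^J$ successful searches, so the saving survives. We must also retrieve the examples in each region quickly, which we do with a depth-first traversal.

### 3.2 The Heavy and Light Cases

Let $\rho=P^{-2}=d^{-K/10000}$. The first lemma applies when some noticeable part of the data stays correlated with a region under every reweighting.

**Lemma 3.2 (Heavy Case).** There is an algorithm that takes a list $S$ of $m=\rho^{-25}$ examples and outputs a rule in time $\tilde O(d^{0.992K})$. Suppose that some $S_0\subseteq S$ with $|S_0|\ge\rho m/2$ has the following property: for all nonnegative weights $w$, some $K$-tuple $u$ satisfies
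$$\Big|\sum_{(x,y)\in S}w_xy\,\mathbf 1_{R_u}(x)\Big|\ge\rho\sum_{(x,y)\in S_0}w_x .$$
Then the rule explains $S$ at rate $\rho$.

*Proof.* Given weights, write $G(u)=\frac1m\sum_{(x,y)\in S}w_xy\,\mathbf 1_{R_u}(x)$. Put $\tau=\rho^{10}$.

*Detection.* We first show how to either find $u$ with $|G(u)|\ge\tau$ or certify that $|G(u)|<\rho^5$ for all $u$. Partition $[d]^{K/2}$ into blocks of size $\rho^{-50}=d^{K/200}$. For every pair of blocks $(B,B')$, we compute
$$\sum_{v\in B,\,v'\in B'}G(vv')^{20}.$$
We have $\mathbf 1_{R_{vv'}}=\mathbf 1_{R_v}\mathbf 1_{R_{v'}}$. Expanding the power therefore writes this sum as the inner product of a vector that depends on $B$ and a vector that depends on $B'$. Both have dimension $m^{20}=d^{K/20}$, and all these vectors can be built in time $\tilde O(d^{0.55K})$. There are $d^{0.495K}$ blocks, so Theorem 2.2 computes all the sums in time $\tilde O(d^{0.99K})$.

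If every sum is less than $\rho^{100}$, then $|G(u)|<\rho^5$ for all $u$. Otherwise, take one pair of blocks whose sum is at least $\rho^{100}$. The sum has $\rho^{-100}$ summands, so one of them is at least $\rho^{200}=\tau^{20}$. We find it by exhaustive search in this pair of blocks.

*Reweighting.* Start with unit weights. When round $t$ finds a tuple $u_t$, let $s_t$ be the sign of $G(u_t)$. Define
$$W_y(x)=\prod_t\big(1-\tau s_ty\,\mathbf 1_{R_{u_t}}(x)\big),\qquad y\in\{\pm1\},$$
and give the example $(x,y)$ weight $W_y(x)$. Each round decreases the mean weight by $\tau|G(u_t)|\ge\tau^2$. Hence there are at most $\tau^{-2}=d^{0.002K}$ rounds, which gives the runtime. Moreover,
$$1/4\le(1-\tau^2)^{\tau^{-2}}\le W_{+1}(x)W_{-1}(x)\le1.$$

The rule $h$ predicts $y$ if $W_{-y}(x)\ge8\rho^{-2}$, and abstains if this holds for neither label. A wrongly predicted example has weight at least $8\rho^{-2}$. Since the mean weight is at most $1$, we get $\mathrm{err}_S(h)\le\rho^2m/8$.

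At termination, the hypothesis of the lemma shows that $S_0$ has total weight less than $\rho^4m$. An example on which $h$ abstains has weight more than $\rho^2/32$. So $h$ abstains on at most $32\rho^2m\le\rho m/4$ examples of $S_0$, and $\mathrm{cov}_S(h)\ge\rho m/4$. Finally, $|h|+\Lambda=\tilde O(\rho^{-20})\le\rho^2m/8$. ∎

The second lemma applies when no short genuine tuple is much more likely than $d^{-j}$, where $j$ is its length.

**Lemma 3.3 (Light Case).** Let $\ell\in\{b,k\}$ and $V=d^\ell$. There is an algorithm that, given samples from a labeled distribution, runs in time $V^{1-10\beta}$ and outputs a rule of at most that length which never abstains. Suppose that the labels are given by some $f\in\mathcal C_\ell$, and that every genuine tuple $u$ of length $j\le\ell/g$ satisfies
$$\Pr[R_u]\le d^{-j}V^{7\beta}.$$
Then, with probability at least $0.9$, the rule has error at most $V^{-\beta}$.

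*Proof.* *Sparse features.* Draw $V^{1/g}$ examples. For each $j\le\ell/g$, keep the $j$-tuples that hit at most a $2d^{-j}V^{7\beta}$ fraction of them. By Chernoff bounds, with probability at least $0.99$, all genuine tuples of these lengths are kept, and every kept $j$-tuple has probability at most $4d^{-j}V^{7\beta}$.

Let $z_j(x)$ be the set of kept $j$-tuples that hit $x$. Then $\mathbb E|z_j(x)|\le4V^{7\beta}$. Call $x$ *sparse* if $|z_j(x)|\le L:=\lceil V^{9\beta}\rceil$ for every $j$. By Markov's inequality, $x$ fails to be sparse with probability $\tilde O(V^{-2\beta})$.

For each $i\in\{0,\dots,\ell\}$, write $i=i_1+\dots+i_g$ with $0\le i_r\le\ell/g$. Let $\phi_i(x)$ be the indicator vector of $z_{i_1}(x)\times z_{i_2}(x)$, which has dimension at most $V^{2/g}$. Let $\psi_i(x)$ be the indicator vector of $z_{i_3}(x)\times\dots\times z_{i_g}(x)$, which has dimension at most $V^{1-2/g}$. For sparse $x$, the matrix $\phi_i(x)\psi_i(x)^\top$ has at most $L^g$ nonzero entries.

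Since the short genuine tuples are kept, every $Q_I$ with $|I|=i$ has the form
$$Q_I(x)=\langle p,\phi_i(x)\rangle\,\langle q,\psi_i(x)\rangle, \tag{1}$$
where $p$ and $q$ are the indicator vectors of products of the terms in $I$.

*A weak hypothesis.* Draw $m=\lceil V^{1-1.5/g}\rceil$ new examples, and let $w$ be any probability distribution on the sparse ones. Define
$$\mathbf A_i=\sum w_xy\,\phi_i(x)\psi_i(x)^\top .$$
The absolute values of its entries have sum $A\le L^g$. By (L3) and (1), some $i$ satisfies $\|\mathbf A_i\|_{\infty\to1}\ge1/\lambda$.

Sample $V^{3/g}$ columns of $\mathbf A_i$ independently, with probabilities proportional to their $\ell_1$ norms. Rescale each to have $\ell_1$ norm $AV^{-3/g}$, and call the resulting matrix $\hat{\mathbf A}$. For a sign vector $p$, the quantity $\|\hat{\mathbf A}^\top p\|_1$ is an average of $V^{3/g}$ independent variables in $[0,L^g]$ with mean $\|\mathbf A_i^\top p\|_1$.

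Put $\Gamma=\kappa/(2\lambda L^g)$, so that $1/\Gamma\le V^{0.1/g}$. Apply Hoeffding's inequality and a union bound over the at most $2^{V^{2/g}}$ sign vectors. Except with probability $e^{-V^{2/g}}$, every $p$ satisfies
$$\big|\,\|\hat{\mathbf A}^\top p\|_1-\|\mathbf A_i^\top p\|_1\big|\le\kappa/(4\lambda).$$
Theorem 2.3, applied to $\hat{\mathbf A}$, then gives $p$ with $\|\mathbf A_i^\top p\|_1\ge\kappa/(2\lambda)$.

Let $q$ be the sign vector of $\mathbf A_i^\top p$. The function $\chi=\langle p,\phi_i\rangle\langle q,\psi_i\rangle/L^g$ takes values in $[-1,1]$ on sparse points, and $\sum w_xy\,\chi(x)\ge\Gamma$. We try every $i$ and keep the best function.

*Boosting.* Start with unit weights on the sparse examples. In round $t$, find $\chi_t$ as above for the normalized weights, and multiply the weight of $(x,y)$ by $1-\Gamma y\chi_t(x)/2$. Run $T=\lceil5\Gamma^{-2}\ln m\rceil\le V^{0.21/g}$ rounds.

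The total weight ends at most $me^{-T\Gamma^2/2}$. We have $1-r\ge e^{-r-r^2}$ for $|r|\le1/2$. Hence an example with $y\sum_t\chi_t(x)\le0$ would end with weight at least $e^{-T\Gamma^2/4}$, which exceeds the total. So the sign of $\sum_t\chi_t$ is correct on all the sparse examples.

The rule $h$ outputs this sign on sparse points and $+1$ elsewhere, with ties broken arbitrarily. It is described by the kept tuples and $T$ pairs of sign vectors, so $|h|\le V^{1-1.75/g}$. With probability at least $0.99$, it errs on only an $\tilde O(V^{-2\beta})$ fraction of the $m$ examples. By Lemma 2.5, its error is at most
$$\tilde O(V^{-2\beta}+V^{-0.25/g})\le V^{-\beta}.$$

*Runtime.* Computing the sets $z_j(x)$ takes time $\tilde O(mV^{1/g})=\tilde O(V^{1-0.5/g})$. We store the matrices $\mathbf A_i$ sparsely, and their entries have $\tilde O(T)$ bits. Each round therefore takes time $\tilde O(mL^g+V^{1/2})$. The total is at most $V^{1-0.4/g}\le V^{1-10\beta}$. ∎

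### 3.3 Finding One Rule

In the following procedure, a *sample* consists of independent uniform draws from the input list. To *test* a rule is to return it if it explains the current sample at rate $100\eta$.

**Algorithm 1: $\mathrm{Probe}(S)$, for a list $S$ of $m_*$ examples.** Repeat the following $\Lambda$ times, and return $\perp$ if no test succeeds.

1. Draw a sample of size $\rho^{-25}$. Run Lemma 3.2 on it and test the output.
2. For each $j\in\{0,\dots,a\}$ and each power of two $t\le4\lambda d^a$, draw a sample of size $4tm_0$. Also draw $\lceil\Lambda\lambda d^j/t\rceil$ uniformly random $j$-tuples. For each such tuple $u$, let $S_u$ be the part of the sample that it hits.
   - (a) Test the two constant rules on $R_u$.
   - (b) Suppose that $j=a$, $t>P^2/2$, and $m_0\le|S_u|\le8m_0$. Test the constant rules on $R_{uv}$ for all tuples $v$ of length at most $b$. Then run Lemma 3.3 with $\ell=b$ on the uniform distribution over $S_u$, and test the output restricted to $R_u$.

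**Proposition 3.4.** Probe runs in time $\tilde O(m_*)$. With probability at least $1-2N^{-10}$, both of the following hold.

1. Any rule that it returns explains $S$ at rate $3600\eta$.
2. If $S$ is labeled by a function in $\mathcal C_K$, it returns a rule.

*Proof.* *Runtime.* Step 1 takes time $\tilde O(d^{0.992K})\le\tilde O(m_*)$. For each pair $(j,t)$, computing the lists $S_u$ takes time
$$\tilde O\big((\lambda d^j/t+1)\,tm_0\big)=\tilde O(\lambda d^am_0)=\tilde O(d^KP^{-3\beta}).$$
Step 2(b) costs $\tilde O(P^2)$ per tuple, and it is applied to $\tilde O(\lambda d^a/P^2)$ tuples. This is also within the bound.

*First claim.* Every sample has size at most $m_*$, and $\tilde O(1)$ samples are drawn. Apply Lemma 2.5(2) to each of them.

*Second claim.* It suffices to show that one repetition succeeds with probability at least $1/2$. Let $f\in\mathcal C_K$ label $S$. Apply (L2) with $s=a$ to the uniform distribution on $S$, and let $\mathcal F$ be the resulting family of $j$-tuples.

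Tuples of probability at most $1/(4\lambda d^j)$ contribute at most $1/(4\lambda)$ to the sum in (L2). Group the others by the power of two $t$ for which $\Pr[R_u]\in(\frac1{2t},\frac1t]$. There are at most $\Lambda/20$ groups, so some group has total probability at least $5/(\lambda\Lambda)$. This group has at least $5t/(\lambda\Lambda)$ members.

With probability at least $1-e^{-5}$, Step 2 draws a member $u$ of this group for this pair $(j,t)$. By a Chernoff bound, $m_0\le|S_u|\le8m_0$ with probability at least $0.99$. We distinguish three cases.

*Case I: the regions in $\mathcal F$ are $2\eta$-pure.* The expected number of examples in $S_u$ with the minority label is at most $8\eta m_0$. It is at most $80\eta m_0$ with probability at least $0.9$. Since $2\Lambda\le\eta m_0$, a test in Step 2(a) then succeeds.

*Case II: the tuples in $\mathcal F$ are genuine of length $a$, and $t\le P^2/2$.* Here $\Pr[R_u]>\rho$. Let $S_0$ be the part of the sample in Step 1 that $u$ hits. With probability at least $0.99$, it makes up at least a $\rho/2$ fraction of that sample.

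Given weights that do not vanish on $S_0$, normalize them on $S_0$ and apply (L3) to $f_u\in\mathcal C_b$. The resulting $Q_I$ is a sum of at most $P$ indicators. So some tuple $v$ of length at most $b$ satisfies
$$|\mathbb E[y\mathbf 1_{R_v}]|\ge1/(\lambda P)\ge\rho.$$
Pad $uv$ to length $K$ by repeating a literal. This verifies the hypothesis of Lemma 3.2, so the test in Step 1 succeeds.

*Case III: the tuples in $\mathcal F$ are genuine of length $a$, and $t>P^2/2$.* Step 2(b) is applied to $S_u$, which is labeled by $f_u\in\mathcal C_b$. Put $\theta_i=P^{2\beta}d^{b-i}\lambda_{b-i}$.

First suppose that some genuine tuple $v$ of $f_u$ hits at least $\theta_{|v|}$ examples of $S_u$. Take a longest such $v$. If $|v|=b$, all these examples share a label. Otherwise, apply (L1) to $(f_u)_v$ with $s=b-|v|$. It shows that all but $\eta\theta_{|v|}$ of them share a label. Since $2\Lambda\le\eta P^{2\beta}$, a constant rule on $R_{uv}$ passes the test.

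Now suppose that there is no such $v$. Then every genuine $i$-tuple of $f_u$ hits at most a $\theta_i/m_0\le d^{-i}P^{7\beta}$ fraction of $S_u$. With probability at least $0.9$, Lemma 3.3 returns a rule with at most $\eta|S_u|$ errors. Its length is at most $P^{1-10\beta}$, and $P^{1-10\beta}+2\Lambda\le\eta m_0$. So its restriction to $R_u$ passes the test. ∎

### 3.4 Proof of Theorem 3.1

Draw $M$ examples. Attach to each an independent uniform *tag* from $[M^3]$, and sort the examples by tag. The tags are distinct with probability at least $1-1/M$.

We build a decision list whose rules may read the tag. When a rule is appended, the examples that it covers are *removed*. Tags let us confine a rule to the part of a region on which it was checked.

Define capacities $c_j=m_*d^{J-j}\lambda_{J-j}$ for $0\le j\le J$. A call at depth $j$ is *productive* if it removes at least $d^{J-j}$ examples, including those removed in its recursive calls.

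**Algorithm 2: $\mathrm{Peel}(u,S)$, for a tuple $u$ of length $j$ and a list $S$ with $|S|\le c_j$.** Call $S$ *full* if $|S|=c_j$ on entry.

1. If $j=J$: when $S$ is full, run $\mathrm{Probe}(S)$ and append the rule it returns, if any. Then return.
2. For each literal $\ell\in[d]$, repeat the following.
   - Let $S'$ be the first $c_{j+1}$ remaining examples of $S$ that $\ell$ hits, or all of them if there are fewer.
   - Call $\mathrm{Peel}(u\ell,S')$.
   - Stop repeating if $S'$ was not full or the call was not productive.
3. If $S$ is full and all but at most $\eta c_j$ of its remaining examples share a label, append the constant rule with that label.

Every rule appended by this call is restricted to points of $R_u$ whose tag is at most the largest tag in $S$. This restriction costs at most $\Lambda$ bits. By induction on the depth, the remaining examples that satisfy it are exactly the remaining examples of $S$.

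The main algorithm calls Peel with the empty tuple and the whole sample, which is allowed because $M<c_0$. Let $S^*$ be the list of examples that remain. If $|S^*|\le\eta M$, we append the constant rule $+1$. Otherwise, we append the output of Lemma 3.3, run with $\ell=k$ on the uniform distribution over $S^*$.

**Runtime.** Let $n_j$ be the number of calls at depth $j$. In each loop of Step 2, every call except the last is productive. Calls at the same depth remove disjoint sets of examples. Hence
$$n_j\le d\,n_{j-1}+Md^{j-J}.$$
Since $kM\le d^J$, it follows that $n_j\le2d^j$. In particular, Probe is called at most $2d^J$ times, and we may assume that the conclusions of Proposition 3.4 hold in every call.

Preparing a call at depth $j$ takes one scan of the parent's list. These scans, together with Step 3, take total time
$$\sum_j\tilde O(d^jc_{j-1})=\tilde O(\lambda m_*d^J)=\tilde O(NP^{-\beta}).$$
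The calls to Probe take time $\tilde O(d^Jm_*)$, which is smaller.

Each rule returned by Probe removes at least one example, and it can be applied to its list in time $\tilde O(m_*^2)$. The total for these rules is $\tilde O(Md^{2K})=\tilde O(N^{1-1.5\beta})$. Lemma 3.3 takes time $N^{1-10\beta}$. Altogether, the time is $\tilde O(NP^{-\beta})\le N^{1-\sigma/2}$.

**Claim 3.5.** Let $u$ be genuine of length $j$. Every call $\mathrm{Peel}(u,S)$ has the following properties.

1. When it returns, every genuine extension $v$ of $u$ with $j<|v|\le J$ hits fewer than $c_{|v|}$ remaining examples of $S$.
2. If $S$ is full, the call is productive.

*Proof.* We use downward induction on $j$. For $j=J$, the first property is vacuous. The list is labeled by $f_u\in\mathcal C_K$, so the second follows from Proposition 3.4.

Let $j<J$, and let $v$ be a genuine extension of $u$ whose next literal is $\ell$. Then $u\ell$ is genuine. By the second property at depth $j+1$, the loop for $\ell$ ends only with a list $S'$ that is not full. That list contains all remaining examples of $S$ that $\ell$ hits. This proves the bound for $v=u\ell$. For longer $v$, apply the first property to this last call. Later removals only decrease the counts.

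Now apply (L1) to $f_u$ and the examples of $S$ that remain after Step 2, with $s=J-j$ and $\theta=m_*$. All but at most $\eta c_j$ of them share a label. If $S$ is full, Step 3 therefore removes all of them. The call has then removed $c_j\ge d^{J-j}$ examples. ∎

**Error.** Apply Claim 3.5 to the first call. Every genuine $j$-tuple with $1\le j\le J$ hits fewer than $c_j\le Nd^{-j}$ examples of $S^*$. If $|S^*|>\eta M\ge N^{1-3\beta}$, the hypothesis of Lemma 3.3 therefore holds. We assume that this algorithm succeeds.

Let $H$ be the final decision list. We bound its number of errors on the sample plus its description length.

- Rules from Probe explain their lists at rate $3600\eta$ and cover disjoint sets of examples. The term $\Lambda$ in Definition 2.4 pays for restricting them. They contribute at most $3600\eta M$.
- A rule from Step 3 at depth $j$ contributes at most $\eta c_j+2\Lambda\le2\eta c_j$. Its call removes $c_j$ examples in total, so there are at most $M/c_j$ such rules at depth $j$. Over all depths, they contribute at most $2k\eta M$.
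- The last rule contributes at most $\eta M+N^{1-10\beta}+\Lambda\le3\eta M$.

The tagged examples are independent and identically distributed. By Lemma 2.5(1), $H$ has error $O(k\eta)$ on a fresh example with a fresh tag. We fix the tag to one random value. By Markov's inequality, the resulting hypothesis has error $O(k\eta)$ with probability at least $0.95$. It can be evaluated in time $\tilde O(M)$.

The failure probabilities sum to less than $1/3$. We stop the algorithm if it exceeds its time bound. ∎

### 3.5 Proof of Theorem 1.5

**Lemma 3.6.** If $1/\eta\ge1600$ is an integer, DNF formulas satisfy Condition 2.1 with $\lambda_1=\dots=\lambda_k=\lambda=1/\eta$.

*Proof.* Every negative example is hit by a genuine $s$-tuple.

For (L1), this shows that there are at most $d^s\theta=\eta\theta_0$ negative examples.

For (L2), suppose that negative examples have probability at least $\eta$. Then we take $\mathcal F$ to be the family of all genuine $s$-tuples. Otherwise, we take the empty tuple alone.

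For (L3), take $I=\emptyset$ if negative examples have probability at most $1/3$. Otherwise take $I=[\ell]$, for which $Q_I$ vanishes on positive examples and is at least $1$ on negative ones. In both cases, $|\mathbb E[fQ_I]|\ge1/3$. ∎

*Proof of Theorem 1.5.* Repeat a term to raise the number of terms to the least multiple $k'$ of $k_0$ with $k'\ge k$. Let $N=(2n)^{k'}$.

If $\epsilon\ge N^{-\sigma/2}$, apply Theorem 3.1 with $1/\eta=\lfloor N^\sigma\rfloor$. The error is $O(k'\eta)\le\epsilon$. The time is $N^{1-\sigma/2}$, which is at most $n^{(1-\sigma/4)k}$ once $n$ and $k$ exceed absolute constants. For bounded $k$, it is $\mathrm{poly}(n)$. For bounded $n$, we can instead memorize the examples in time $\mathrm{poly}(1/\epsilon)$.

If $\epsilon<N^{-\sigma/2}$, the elimination algorithm of [Val84] takes time $\mathrm{poly}(N,1/\epsilon)=\mathrm{poly}(1/\epsilon)$. The theorem follows with $\alpha=\sigma/4$. ∎

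## 4 Functions of $k$ Terms

For a general function of terms, the label no longer tells us which examples falsify every term. The substitute, as in [BS90], is that two examples with the same set of false terms have the same label. We pay a factor for each additional term that can be false.

**Lemma 4.1.** If $1/\eta\ge1600$ is an integer, functions of terms satisfy Condition 2.1 with $\lambda_i=\eta^{-i}$ and $\lambda=(4k/\eta)^k$.

*Proof.* *(L1).* Examples on which every term is true share a label. Every other example is hit by a genuine $1$-tuple, so there are at most $d\theta_1=\eta\theta_0$ of them.

*(L2).* Let $\mu_j$ be the sum of $\Pr[R_u]$ over all genuine $j$-tuples, so that $\mu_0=1$. Take the largest $j\le s$ with $\mu_j\ge\eta^j$. If $j=s$, the family of all genuine $s$-tuples works.

Otherwise, $\mu_{j+1}<\eta\mu_j$. Fix an assignment for each genuine $j$-tuple $u$. The points of $R_u$ at which only the assigned terms are false share a label. Every other point of $R_u$ is hit by a genuine extension of $u$ by one literal. Summing over $u$, the minority labels have total probability at most $\mu_{j+1}<\eta\mu_j$. Hence the $2\eta$-pure regions have total probability at least $\mu_j/2\ge1/(2\lambda)$.

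*(L3).* Choose $I$ to maximize $(4k)^{|I|}\,\mathbb E[Q_I]$. Comparing with the empty set gives $\mathbb E[Q_I]\ge(4k)^{-k}$. For each $i\notin I$,
$$\mathbb E\big[Q_I\cdot\mathbf 1\{T_i\text{ is false}\}\big]\le\mathbb E[Q_{I\cup\{i\}}]\le\frac{\mathbb E[Q_I]}{4k}.$$
Thus at least three quarters of $\mathbb E[Q_I]$ comes from points whose set of false terms is exactly $I$. These points share a label, so $|\mathbb E[fQ_I]|\ge\mathbb E[Q_I]/2\ge1/\lambda$. ∎

*Proof of Theorem 1.6.* Add unused terms to reach $k'$ terms, as before. Set $1/\eta=\lceil Ck'/\epsilon\rceil$ for a large absolute constant $C$.

If $4k'/\eta\le d^\sigma$, then $\lambda\le N^\sigma$. Theorem 3.1 gives error at most $\epsilon$, and we bound the time as in Section 3.5.

Otherwise, $d\le(k/\epsilon)^{O(1)}$. List the genuine tuples in order of decreasing length. The first one that hits a point accounts for all of its false terms, and so determines its label. Thus $f$ is a decision list whose tests have at most $k$ literals. Rivest's algorithm [Riv87] learns it in time $\mathrm{poly}(d^k,1/\epsilon)=(k/\epsilon)^{O(k)}$. ∎

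## 5 Discussion

We have shown that the exponent $k$ is not optimal for learning $k$-term DNF, or for learning functions of $k$ terms. Several questions remain.

First, our saving is the product of several small constants, and the algorithm relies on fast matrix multiplication. The result is therefore only of asymptotic interest, and it would be valuable to obtain a substantial value of $\alpha$.

Second, we do not know whether the dependence on $\epsilon$ in Theorem 1.6 can be made a fixed polynomial. Generic boosting does not give this directly, because evaluating our hypothesis on a new sample of size $M$ is too slow.

Third, our analysis uses the fact that the labels are noiseless. Finally, we have not resolved Question 1.3.

## Appendix A: Details Deferred from Section 2

*Proof of Lemma 2.5.* Let $X$ be binomial with mean $\mu$, and let $t>0$. The lower Chernoff bound gives $\mu\le2X+8t$, except with probability $e^{-t}$. Since $\mathbb Ee^X\le e^{2\mu}$, we also have $X\le2\mu+t$, except with probability $e^{-t}$.

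For each rule $h$, take $t=|h|+\Lambda$. Apply the first inequality to $\mathrm{err}_{S'}(h)$ and the second to $\mathrm{cov}_{S'}(h)$. Kraft's inequality gives $\sum_he^{-|h|}\le1$. So, with probability at least $1-2e^{-\Lambda}$, both inequalities hold for all rules. This proves the first part.

For the second part, let $s=\mathrm{cov}_{S'}(h)$, and suppose that $h$ explains $S'$ at rate $\zeta\le1/16$. The two inequalities give
$$m\,\mathrm{err}_{\mathcal D}(h)\le8\zeta s,\qquad m\,\mathrm{cov}_{\mathcal D}(h)\ge s/4 .$$
Since $|h|+\Lambda\le\zeta s$ and $|S|\ge m$, we conclude that
$$\mathrm{err}_S(h)+|h|+\Lambda\le9\zeta s\,|S|/m\le36\zeta\,\mathrm{cov}_S(h).\qquad∎$$
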